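\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{The Sullivan conjecture}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ud}{\underline{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}

\begin{document}

\title{Complete intersections, anomaly cancellation and the Sullivan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Sullivan conjecture asserts that a smooth complete intersection of complex dimension $n\geq 3$ is determined up to diffeomorphism by its total degree, Pontrjagin classes and Euler characteristic. It is known for $n=3$, and Crowley and Nagy proved it for $n=4$. We prove the conjecture for all but finitely many $n$, and also for $5\leq n\leq 9$. Our method is to take the normal invariant of a complete intersection in stable cohomotopy, cancel its anomaly under the $p$-adic units, and combine the resulting invariance with a factorization formula.
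\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection{Background}

For a list $\ud=(d_1,\dots,d_k)$ of positive integers, let $X_n(\ud)\subset \CP^{n+k}$ be a transverse intersection of hypersurfaces of degrees $d_1,\dots,d_k$. Its diffeomorphism type depends only on $n$ and $\ud$, but different lists may give the same manifold. Let $x$ be the hyperplane class. The {\em total degree} $d=d_1\cdots d_k$ is the value of $x^n$ on the fundamental class, and the total Pontrjagin class is
\begin{equation}\label{pont}
(1+x^2)^{n+k+1}\prod_{i=1}^k(1+d_i^2x^2)^{-1}.
\end{equation}
The {\em Sullivan data} of $X_n(\ud)$ are the total degree, the coefficients of $x^{2j}$ in (\ref{pont}) for $2j\leq n$, and the Euler characteristic. The central problem on the classification of these manifolds is the following (see \cite{Kr, CN}).

\begin{conjecture}
Let $n\geq 3$. If $X_n(\ud)$ and $X_n(\ud')$ have the same Sullivan data, then they are diffeomorphic.
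\end{conjecture}

Let us recall what is known. The case $n=3$ follows from the work of Wall \cite{Wa} and Jupp \cite{Ju}. The statement up to homeomorphism was proved by Fang-Klaus \cite{FK} for $n=4$ and by Fang-Wang \cite{FW} for $n=5,6,7$. Fang \cite{Fa} studied total degrees without small prime factors. Crowley and Nagy \cite{CN} proved the conjecture for $n=4$. In general dimensions, Baraglia \cite{Ba} showed that the $\alpha$-invariant gives no counterexample, and one has the following theorem, in which $\nu_p$ is the $p$-adic valuation.

\begin{theorem}[Kreck-Traving, Theorem A in \cite{Kr}]
The conjecture holds for total degrees $d$ such that $\nu_p(d)\geq \frac{2n+1}{2(p-1)}+1$ for all primes $p$ with $p(p-1)\leq n+1$.
\end{theorem}

To our knowledge the conjecture has been open in every dimension $n\geq 5$. Our main result is the following.

\begin{theorem}\label{main}
There is an integer $n_0$ such that the Sullivan conjecture holds for every $n\geq n_0$. It also holds for $5\leq n\leq 9$.
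\end{theorem}

In the remaining dimensions we have a complement to the Kreck-Traving theorem.

\begin{theorem}\label{main2}
Let $n\geq 3$, and let $X_n(\ud)$ and $X_n(\ud')$ have the same Sullivan data. Suppose that for each prime $p<100$ the nonzero numbers $\nu_p(d_i)$ agree, up to order, with the nonzero numbers $\nu_p(d_i')$. Then the two manifolds are diffeomorphic. The hypothesis at $p$ holds automatically if
$$\nu_p(d)\leq \max\left\{1,\ \frac{n}{3(p-1)}\right\}.$$
\end{theorem}

\begin{remark}
We do not compute $n_0$, which depends on an asymptotic form of the nilpotence theorem. For $10\leq n<n_0$ we do not prove the full conjecture.
\end{remark}

\subsection{Twisted Witten classes}

Han, Huang, Liu and Zhang \cite{HHLZ} derive the Witten-Freed-Hopkins anomaly cancellation as follows. They twist the Witten class by auxiliary bundles, and correct it by a factor depending only on characteristic classes, so that it becomes modular. Its weight then forces a factorization formula. Finally a divisibility theorem shows that the anomaly vanishes.

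A complete intersection carries a twisted class of the same kind. Write the Witten class as $\mathcal{W}=\prod x_j/\sigma(x_j)$, where $\sigma$ is the Weierstrass function. For a generic linear projection $\pi: X=X_n(\ud)\to \CP^n$,
\begin{equation}\label{witten}
\pi_*\mathcal{W}(TX)=\mathcal{W}(T\CP^n)\cdot\prod_{i=1}^k\frac{\sigma(d_ix)}{\sigma(x)}.
\end{equation}
This class depends only on the Sullivan data. The last factor has a lift $e$ to the twisted stable cohomotopy of $\CP^n$, namely the normal invariant of $X$ \cite{BM, CN}. By Kreck's modified surgery, it suffices to prove the same statement for $e$. The possible discrepancy is torsion, so modular forms themselves cannot detect it.

We study $e$ one prime at a time, by an argument that resembles the scheme of \cite{HHLZ}. Line bundles are analogous to the $E_8$-bundles, and the substitutions $x\mapsto ux$, with $u$ a $p$-adic unit, to the modular transformations. Under such a substitution $e$ acquires an anomalous factor. A finite difference argument, of the kind that defines the cubic refinements in \cite{HHLZ}, shows that this factor depends only on the Pontrjagin classes. After it is cancelled, $e$ is invariant.

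\subsection{Equal and unequal valuations}

When the $p$-adic valuations of the two lists agree, the anomalous factors account for the whole difference between $e$ and $e'$. This step uses the Segal conjecture for the circle. The idea of applying it to the Sullivan conjecture is due to Crowley and Nagy \cite{CN}.

When the valuations differ, we write a factorization formula
$$e-e'=C\cdot\delta,$$
where $\delta$ is an invariant torsion class. The torsion is filtered by pieces of nonzero weight, so $\delta$ is killed by $p^{o(n)}$. On the other hand, unless $\nu_p(d)$ is very large, equality of the Pontrjagin classes forces the two lists to share many powers of $p$. This makes $C$ divisible by $p^{\lfloor\varepsilon n\rfloor}$ for some $\varepsilon>0$, and so $C\delta=0$. Adams filtration was first applied to this problem by Kreck and Traving. The Hopkins-Smith vanishing curve was used to bound torsion exponents by Burklund \cite{Bu}.

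\subsection{Organization of the paper}

In Section \ref{normal} we review normal invariants and Kreck's criterion. In Section \ref{local} we state the results at a single prime and deduce Theorems \ref{main} and \ref{main2}. Section \ref{proofs} contains the homotopy theoretic proofs. In Section \ref{arith}, which is independent of Section \ref{proofs}, we study the valuations of the degrees.

\section{Normal invariants of complete intersections}\label{normal}

Let $L$ be the hyperplane bundle and $\Sp$ the sphere spectrum. Let $\xi$ be an oriented virtual real bundle of rank $0$ on $\CP^n$, and let $Y_\xi$ be the Thom spectrum of $-\xi$. It has one cell in each of the dimensions $0,2,\dots,2n$. For a spectrum $E$ put
$$A_n(\xi;E)=[Y_\xi,E],\qquad A_n(\xi)=A_n(\xi;\Sp).$$
Since $[\CP^n,SO]=0$ \cite{Fu}, these groups depend, up to canonical isomorphism, only on the class of $\xi$ in $\widetilde{KO}(\CP^n)$. We call this class the {\em twist}. The Thom diagonals make $A_n=\bigoplus_\xi A_n(\xi)$ a commutative graded ring. Restriction to a point gives the {\em degree} $A_n(\xi)\to\ZZ$, whose kernel is finite.

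Complex bundles will be regarded as real ones. With $y=L-\CC$ one has $KO(\CP^\infty)=\ZZ[[y]]$ and $KO(\CP^{2m})=\ZZ[y]/(y^{m+1})$ \cite{Fu}. Moreover
\begin{equation}\label{Pj}
L^b-\CC=\sum_{j\geq 1}P_j(b)y^j,\qquad P_j(b)=\frac{2}{(2j)!}\prod_{i=0}^{j-1}(b^2-i^2).
\end{equation}

For $c\in\ZZ$ let $[c]$ be the self-map of $\CP^n$ with $[c]^*L=L^c$. For $b\geq 1$ the fibrewise $b$-th power $L\to L^b$ defines a class $\eta(b)\in A_n(L^b-L)$ of degree $b$, which is restricted from $\CP^\infty$. Composition of power maps and complex conjugation give
\begin{equation}\label{cocycle}
\eta(bc)=\eta(c)\cdot[c]^*\eta(b),\qquad [-1]^*\eta(b)=\eta(b).
\end{equation}

From now on $X=X_n(\ud)$ and $X'=X_n(\ud')$ have the same Sullivan data, $n\geq 3$ and $m=\lfloor n/2\rfloor$. Adding entries equal to $1$, we assume that both lists have length $k$. By (\ref{pont}),
\begin{equation}\label{sums}
\prod_i d_i=\prod_i d_i',\qquad \sum_i d_i^{2j}=\sum_i d_i'^{\,2j}\quad (0\leq j\leq m).
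\end{equation}
Put
$$\xi=\sum_i(L^{d_i}-L),\qquad e=\prod_i\eta(d_i)\in A_n(\xi),$$
and define $\xi'$ and $e'$ likewise. By (\ref{Pj}) and (\ref{sums}), $\xi-\xi'$ is divisible by $y^{m+1}$. Hence $\xi=\xi'$ on $\CP^{2m}$.

Let $BO\langle n+1\rangle$ be the $n$-connected cover of $BO$, and let $R$ be its Thom spectrum. We define a class $o\in A_n(\xi-\xi';R)$. If $\xi=\xi'$ on $\CP^n$, put $o=1$. Otherwise $n$ is odd, and $\xi'-\xi$ is pulled back from the top cell $S^{2n}$. The bundle on $S^{2n}$ lifts uniquely to $BO\langle n+1\rangle$, and $o$ is the resulting Thom class. It restricts to $1$ on $\CP^{2m}$. It is fixed by $[-1]^*$, because $2\pi_{2n}BO=0$ for odd $n$.

Recall that a normal $(n-1)$-smoothing in a fibration $B\to BO$ is an $n$-connected lift to $B$ of the stable normal bundle.

\begin{theorem}[Kreck, Proposition 10 in \cite{Kr}]\label{kreck}
Two complete intersections of dimension $n\geq 3$ with the same Sullivan data are diffeomorphic if they admit bordant normal $(n-1)$-smoothings in their normal $(n-1)$-type.
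\end{theorem}

The next lemma is essentially contained in \cite{CN}.

\begin{lemma}\label{criterion}
If $e=o\cdot e'$ in $A_n(\xi;R)$, then $X$ and $X'$ are diffeomorphic.
\end{lemma}

\begin{proof}
Choose a linear subspace $\CP^{k-1}$ disjoint from $X$. Its complement is the total space of $L^{\oplus k}$ over $\CP^n$. The equations of $X$ define a fibrewise proper map $L^{\oplus k}\to\bigoplus L^{d_i}$, transverse to the zero section, with zero set $X$. The systems of equations without a common zero on $\CP^{k-1}$ form a connected space. So this map is properly fibre homotopic to $(z_i)\mapsto(z_i^{d_i})$. Thus, under Atiyah duality, $e$ is the bordism class of $X\to\CP^n$ with normal bundle pulled back from $\xi-T\CP^n$. The same holds for $e'$ and $X'$.

By the Lefschetz theorem, the normal $(n-1)$-type of $X$ is $B=\CP^\infty\times BO\langle n+1\rangle$, with the sum of the stable bundle $\xi-(n+1)L$ and the universal bundle. By cellular approximation and Atiyah duality, its $2n$-th bordism group is $A_n(\xi;R)$. The manifold $X$ has a normal $(n-1)$-smoothing in $B$ with class $e$. The chosen lift of $\xi'-\xi$ gives one for $X'$, with class $o\cdot e'$. Now apply Theorem \ref{kreck}.
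\end{proof}

\section{Cancellation formulas at a prime}\label{local}

In this section and the next, we fix a prime $p$ and localize all spectra and all groups $A_n(\xi;E)$ at $p$. Let $u=3$ if $p=2$, and let $u>1$ be a primitive root modulo $p^2$ otherwise. For $l\geq 1$ put
$$\varphi_l=[p^{l-1}]^*\eta(p),\qquad M_l=p^{l-1}(p-1),\qquad r_l=\#\{i:\ p^l\mid d_i\}.$$
Define $r_l'$ likewise, and put $M_0=0$. Then
$$v:=\nu_p(d)=\sum_l r_l=\sum_l r_l'.$$
Write $d_i=p^{v_i}b_i$ with $b_i$ prime to $p$. By (\ref{cocycle}),
\begin{equation}\label{factor}
e=\prod_{l}\varphi_l^{r_l}\cdot\prod_i[p^{v_i}]^*\eta(b_i).
\end{equation}
If $p=2$ and $d$ is even, let $\hat e$ be the product (\ref{factor}) with one factor $\varphi_1$ omitted. Otherwise let $\hat e=e$. Define $\hat e'$ likewise. We say that $\ud$ and $\ud'$ {\em agree at $p$} if $\hat e=\hat e'$ on $\CP^{2m}$.

\subsection{Cancellation of the anomaly}

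\begin{theorem}\label{anomaly}
Let $n$ be even. There is a ring automorphism $\Psi$ of $A_n$ which fixes all the classes $[c]^*\eta(b)$ with $b,c\geq 1$. On each summand $A_n(\zeta)$ it is induced by a self-map of $Y_\zeta$ which acts on $H_{2j}(Y_\zeta)$ as multiplication by $u^j$.
\end{theorem}

\begin{theorem}\label{equal}
If $r_l=r_l'$ for all $l$, then $\ud$ and $\ud'$ agree at $p$. If $p=2$ and $d$ is odd, then $\xi=\xi'$ and $e=e'$ on the whole of $\CP^n$.
\end{theorem}

\subsection{Weights and divisibility}

\begin{theorem}\label{weight}
Let $n$ be even, and let $\delta\in A_n(\zeta)$ be a class of degree $0$ with $\Psi\delta=\delta$.

(i) If $p$ is odd and $n<(p-1)(p^2-p-1)$, then $\delta=0$.

(ii) If $p>100$, then $p^{D}\delta=0$ for $D=1+2\lfloor 2n/p^4\rfloor$.

(iii) For every $p$ there is a function $D_p(n)=o(n)$, independent of $\zeta$ and $\delta$, with $p^{D_p(n)}\delta=0$.
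\end{theorem}

\begin{theorem}\label{divisible}
Let $C=\prod_l\varphi_l^{c_l}$ be a finite product and $J\geq 0$. Put $T_j=\sum_{l>j}c_l$, $w=M_{J+1}$ and
\begin{equation}\label{W}
W=\sum_l c_l\min(M_l,w)=\sum_{j=0}^J(M_{j+1}-M_j)T_j.
\end{equation}
Let $p^a$ be the largest power of $p$ dividing $C$ in $A_n$. Then $a\geq T_0-2n-1$, and
$$a\geq \frac{W-n}{w}\quad(p\ \text{odd}),\qquad a\geq\frac{W/6-n}{w}-2\quad (p=2).$$
\end{theorem}

The next theorem is proved in Section \ref{arith}. It supplies the common factor of $e$ and $e'$.

\begin{theorem}\label{valuations}
Let $N=2m+2$.

(i) For every $j\geq 0$ one has $\nu_p\big(2(r_{j+1}-r_{j+1}')\big)\geq N/M_{j+1}-j-1$.

(ii) Suppose that $r_l\neq r_l'$ for some $l$, and let $\ell$ be the least such index. Put $c_l=\min(r_l,r_l')$. Then $c_\ell\geq 1$, and for $0\leq j\leq \ell-2$,
\begin{equation}\label{Tj}
\sum_{l>j}c_l\ \geq\ \frac{N}{2M_{j+1}}-\frac j2-\frac12\log_p(2v).
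\end{equation}

(iii) If in addition $p=2$ and $2\leq m\leq 4$, then $v\geq m+6$.
\end{theorem}

Together these results give the following local form of the conjecture.

\begin{theorem}\label{agree}
The lists $\ud$ and $\ud'$ agree at $p$ in each of these cases:

(a) $p>100$;

(b) $n\geq n_0(p)$, where $n_0(p)$ depends only on $p$;

(c) $4\leq n\leq 9$.
\end{theorem}

\subsection{Deduction of Theorem \ref{main} and Theorem \ref{main2}}

\begin{lemma}\label{global}
If $\ud$ and $\ud'$ agree at every prime, then $X$ and $X'$ are diffeomorphic.
\end{lemma}

\begin{proof}
By Lemma \ref{criterion}, it is enough to prove $e=o\cdot e'$ at each prime $p$. For even $n$ this is immediate. For $p=2$ and odd $d$ it follows from Theorem \ref{equal}.

In the remaining cases $n$ is odd. The $R$-cohomology class $z=\hat e-o\cdot\hat e'$ vanishes on $\CP^{n-1}$, so it comes from the top cell. The map $[-1]$ preserves all twists and has degree $-1$ on this cell. Hence $[-1]^*z=-z$. But $[-1]^*$ fixes $\hat e$, $\hat e'$ and $o$. Therefore $2z=0$. If $p$ is odd, we are done. If $p=2$, then $e-o\cdot e'=\varphi_1z=2z=0$, since $\varphi_1$ acts on classes from the top cell by its degree.
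\end{proof}

Theorem \ref{main} follows from Lemma \ref{global} and Theorem \ref{agree}, with $n_0=\max_{p<100}n_0(p)$. The first assertion of Theorem \ref{main2} follows from Lemma \ref{global}, Theorem \ref{equal} and Theorem \ref{agree}(a).

For its last assertion, suppose that the valuations differ at $p$. Then $v\geq 2$ and $\log_p(2v)\leq v$. If $\ell=1$, Theorem \ref{valuations}(i) gives $v+1\geq N/(p-1)$. If $\ell\geq 2$, then (\ref{Tj}) with $j=0$ gives $3v\geq N/(p-1)$. In both cases $v>n/(3(p-1))$.

\section{Proofs}\label{proofs}

In this section we prove Theorems \ref{anomaly}, \ref{equal}, \ref{weight}, \ref{divisible} and \ref{agree}. We begin with the results from stable homotopy theory that are needed.

\subsection{Facts from stable homotopy theory}\label{facts}

\begin{itemize}
\item[(F1)] (Feshbach \cite{Fe}.) The Segal conjecture holds for the circle in degree zero. Thus the reduced stable cohomotopy groups satisfy $\varprojlim_n\widetilde\pi^0(\CP^n)=0$.

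\item[(F2)] (Adams \cite{Ad}.) Let $H$ be a module over the mod $2$ Steenrod algebra which is free over the exterior algebra on $Sq^1$ and is zero below degree $b$. Then $\Ext^{s,t}(H,\FF_2)=0$ for $t<b+U(s)$. Here $U(4i+j)=12i,\ 12i+2,\ 12i+4,\ 12i+7$ for $j=0,1,2,3$. In particular $U(s)\geq 3s-2$.

\item[(F3)] For $i\geq 1$ the group $\pi_i\Sp_{(p)}$ is killed by $p^{i+1}$. This is a weak consequence of the vanishing lines of Adams \cite{Ad} and Liulevicius \cite{Li}.

\item[(F4)] (Hopkins-Smith; see \cite[Appendix B]{BHS} and \cite{Ma}.) There is a function $f_p(k)=o(k)$ with the following property. For every connective $p$-local spectrum $Z$ and every $i<k$, an element of $\pi_iZ$ of Adams-Novikov filtration at least $f_p(k)$ is zero. This is a form of the nilpotence theorem \cite{DHS}.
\end{itemize}

\subsection{Proof of Theorem \ref{anomaly} and Theorem \ref{equal}}

Let $\PP_n$ be the multiplicative group of homogeneous elements of degree $1$ in $A_n$. Such an element is a bundle together with a $p$-local fibre homotopy trivialization. So $\PP_n$ is the group of homotopy classes of maps from $\CP^n$ to an infinite loop space, the fibre of $BSO\to BSG_{(p)}$.

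The kernel of the twist $\PP_n\to\widetilde{KO}(\CP^n)$ is the finite $p$-group $1+\widetilde\pi^0(\CP^n)_{(p)}$. By (F1), the twist
\begin{equation}\label{inj}
\widehat\PP:=\varprojlim_n\ \PP_n\otimes\ZZ_p\longrightarrow y\ZZ_p[[y]]
\end{equation}
is injective. The anomalous factors are the classes
$$\alpha(c)=u^{-1}[c]^*\eta(u)\in\varprojlim_n\PP_n,\qquad c\in\ZZ.$$
They are Adams' solution of the Adams conjecture for line bundles. In the next lemma the group law is written additively.

\begin{lemma}\label{poly}
There are $a_j\in\varprojlim\PP_n$ with $\alpha(c)=\sum_{j\geq 1}P_j(c)a_j$. The class $a_j$ vanishes on $\CP^{2j-2}$, and $2a_j$ vanishes on $\CP^{2j-1}$.
\end{lemma}

\begin{proof}
The function $\alpha$ is even by (\ref{cocycle}), and $\alpha(0)=0$. Since $P_j(c)=0$ for $|c|<j$ and $P_j(j)=1$, the $a_j$ exist and are unique.

For $I\subset\{0,\dots,n\}$ let $\mu_I:(\CP^\infty)^{n+1}\to\CP^\infty$ be the product of the coordinates in $I$. By the stable splitting of a product, $\sum_I(-1)^{|I|}\mu_I^*(u^{-1}\eta(u))$ comes from the smash product of the $n+1$ factors. This smash product is $(2n+1)$-connected. Hence on $\CP^n$,
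$$\sum_I(-1)^{|I|}\alpha\Big(\sum_{i\in I}c_i\Big)=0\qquad\text{for all }c_0,\dots,c_n\in\ZZ.$$
So all differences of order $n+1$ of $\alpha$ vanish on $\CP^n$.

Let $\nabla f(c)=f(c+1)-2f(c)+f(c-1)$. Then $\nabla P_1=2$ and $\nabla P_j=P_{j-1}$ for $j\geq 2$. Therefore
$$\nabla^j\alpha(0)=2a_j,\qquad \nabla^{j-1}\alpha(1)-\nabla^{j-1}\alpha(0)=a_j.$$
These are differences of orders $2j$ and $2j-1$, and the lemma follows.
\end{proof}

By the lemma, $\rho(y^j)=a_j$ defines a continuous homomorphism $\rho:y\ZZ_p[[y]]\to\widehat\PP$. For even $n$ it also defines a homomorphism $\rho:\widetilde{KO}(\CP^n)\to\PP_n$. By (\ref{Pj}), $\rho(L^c-\CC)=\alpha(c)$. The classes $L^c-\CC$ span $y\ZZ[y]$, so the twist of $\rho(\zeta)$ is $[u]^*\zeta-\zeta$ for every $\zeta$.

\subsubsection{Proof of Theorem \ref{anomaly}}

For $f\in A_n(\zeta)$ set
$$\Psi f=\rho(\zeta)^{-1}\cdot[u]^*f\in A_n(\zeta).$$
This is a ring homomorphism. It is induced by the composite
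$$Y_\zeta\longrightarrow Y_{\zeta-[u]^*\zeta}\wedge Y_{[u]^*\zeta}\xrightarrow{\ \rho(\zeta)^{-1}\wedge[u]\ }Y_\zeta.$$
Since $\rho(\zeta)$ has degree $1$, this map acts as $u^j$ on $H_{2j}$. In particular it is an equivalence. By (\ref{cocycle}),
$$\eta(u)\cdot[u]^*\eta(b)=\eta(ub)=\eta(b)\cdot[b]^*\eta(u).$$
Pulling back by $[c]$, we see that $f=[c]^*\eta(b)$ satisfies
$$[u]^*f=\alpha(bc)\alpha(c)^{-1}f=\rho(L^{bc}-L^c)f.$$
Thus $\Psi f=f$. \qed

\subsubsection{Proof of Theorem \ref{equal}}

Let $b,c\geq 1$ with $b$ prime to $p$. Choose integers $\lambda_i\geq 0$ such that $u^{\lambda_i}$ converges in $\ZZ_p$ to $b$ or to $-b$. Let $\zeta$ be a limit point of the sums $\sum_{0\leq j<\lambda_i}(L^{cu^j}-\CC)$ in the compact group $y\ZZ_p[[y]]$. By (\ref{Pj}), $[u]^*\zeta-\zeta=L^{bc}-L^c$. The injectivity of (\ref{inj}) gives $b^{-1}[c]^*\eta(b)=\rho(\zeta)$.

Now assume $r_l=r_l'$ for all $l$. Since $\prod b_i=\prod b_i'$, the quotient
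$$\gamma=\prod_i[p^{v_i}]^*\eta(b_i)\Big/\prod_i[p^{v_i'}]^*\eta(b_i')$$
has degree $1$. By the preceding paragraph, $\gamma=\rho(\zeta)$ in $\widehat\PP$ for some $\zeta=\sum\zeta_jy^j$, and
$$[u]^*\zeta-\zeta=\xi-\xi'\in y^{m+1}\ZZ_p[[y]].$$
The operator $[u]^*-1$ is triangular with nonzero diagonal entries $u^{2j}-1$. So $\zeta_j=0$ for $j\leq m$. By Lemma \ref{poly}, $\gamma$ is trivial in $\PP_{2m}\otimes\ZZ_p$. It lies in the kernel of the twist on $\CP^{2m}$, which is a $p$-group, so $\gamma=1$ on $\CP^{2m}$. By (\ref{factor}), $\hat e=\hat e'$ there.

Finally let $p=2$, $d$ odd and $n=2m+1$. The polynomial
\begin{equation}\label{Q}
Q_j(t)=(t-1)(t-9)\cdots(t-8j+7)
\end{equation}
is monic of degree $j$, and its values at odd squares are divisible by $8^jj!$. By (\ref{Pj}) and (\ref{sums}), the coefficient of $y^{m+1}$ in $\xi-\xi'$ is
$$(9^{m+1}-1)\zeta_{m+1}=\frac{2}{(2m+2)!}\sum_i\big(Q_{m+1}(d_i^2)-Q_{m+1}(d_i'^{\,2})\big).$$
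The right side has valuation at least $2m+3$, and $\nu_2(9^{m+1}-1)=3+\nu_2(m+1)$. As $m\geq 1$, it follows that $\zeta_{m+1}$ is even. On $\CP^{n}$ we have $2y^{m+1}=y^{m+2}=0$, so $\xi=\xi'$. Lemma \ref{poly} now gives $\gamma=1$ on $\CP^n$. \qed

\subsection{Proof of Theorem \ref{weight}}

Let $Z$ be the Spanier-Whitehead dual of $Y_\zeta$. It has cells in even dimensions $\geq-2n$, and $\pi_0Z=A_n(\zeta)$. Let $F^s$ be the Adams-Novikov filtration on this group. By Theorem \ref{anomaly}, $\Psi^{-1}$ is induced by a self-map $h$ of $Z$ which acts on $H_{t}(Z)$ as $u^{t/2}$.

The Adams operation $\psi^u$ on $MU_{(p)}$ preserves the unit and acts on $\pi_{t}$ as $u^{t/2}$. Together with $h$, it induces a self-map of the canonical Adams-Novikov tower of $Z$ which covers $h$. The groups $E_1^{s,t}$ are torsion free and vanish for odd $t$. Computing rationally, we find that the self-map acts on $E_1^{s,t}$ as $u^{t/2}$. Hence $F^s/F^{s+1}=0$ for odd $s$, and $\Psi^{-1}$ acts on $F^{2j}/F^{2j+1}$ as $u^j$.

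The class $\delta$ is torsion, so it lies in $F^1$. All its multiples are invariant. By induction on $s$,
\begin{equation}\label{push}
\prod_{0<2j\leq s}(u^j-1)\cdot\delta\in F^{s+1}.
\end{equation}
We have $\nu_p(u^j-1)\leq 2+\nu_p(j)$, so the product has valuation at most $3s/2$. Applying (F4) to $\Sigma^{2n}Z$ proves (iii).

Now let $p$ be odd. Then $\nu_p(u^j-1)=1+\nu_p(i)$ if $j=(p-1)i$, and $u^j-1$ is a unit otherwise. Let $P_*=\FF_p[t_1,t_2,\dots]$ be the dual of the algebra of reduced powers. Filter the $BP$-cobar complex of $Z$ by powers of $(p,v_1,v_2,\dots)$, and then by the degree of the coefficients (see \cite[Section 4.4]{Ra}). This shows that $E_2^{s,t}(Z)=0$ provided that $\Ext_{P_*}^{s,t'}(\FF_p,\FF_p)=0$ for all $t'\leq t+2n$. By the May spectral sequence \cite[Section 3.2]{Ra}, this Ext group is bounded by
\begin{equation}\label{may}
\bigotimes_{i\geq 1,\ j\geq 0}\Lambda(h_{i,j})\otimes\FF_p[b_{i,j}],\qquad |h_{i,j}|=\big(1,2p^j(p^i-1)\big),\quad |b_{i,j}|=\big(2,2p^{j+1}(p^i-1)\big).
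\end{equation}
In a monomial with even $s$, a factor $h_{1,0}$ is accompanied by another $h_{i,j}$. So such a monomial has $t'\geq sp(p-1)$. Thus $E_2^{s,s}(Z)\neq 0$ implies $2n\geq s(p^2-p-1)$. Under the hypothesis of (i) this gives $F^{2p-2}=0$. The product in (\ref{push}) with $s=2p-3$ is a unit, and (i) follows.

For (ii), let $G$ be the $2(p-1)^2$-skeleton of $BP$. Its homology has the basis $1,t_1,\dots,t_1^{p-1}$. We apply the same argument to $Z\wedge DG\wedge G$, with $\Ext_{P_*}(\FF_p,H_*G)$ in place of $\Ext_{P_*}(\FF_p,\FF_p)$. The factor $(i,j)=(1,0)$ then disappears from (\ref{may}). Apart from $h_{1,1}$ and $h_{2,0}$, every remaining generator has $t'\geq sp^2(p-1)$. So $E_2^{s,s}(Z\wedge DG\wedge G)\neq 0$ implies
\begin{equation}\label{line}
(s-2)p^2(p-1)-s\leq 2n+2(p-1)^2.
\end{equation}
If $p>100$ and $s=2(p-1)i$ with $i\geq 1$, then (\ref{line}) gives
$$2n\geq i\big(2p^2(p-1)(p-2)-2p(p-1)\big)\geq ip^4.$$
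Put $I=\lfloor 2n/p^4\rfloor$. Since $\sum_{i\leq I}(1+\nu_p(i))\leq 2I$, formula (\ref{push}) shows that $p^{2I}\delta$ maps to zero in $\pi_0(Z\wedge DG\wedge G)$. The composite $\Sp\to DG\wedge G\to\Sp$ is the Euler characteristic of $G$, which is $p$. Hence $p^{2I+1}\delta=0$. \qed

\subsection{Proof of Theorem \ref{divisible}}

Put $P=p$ if $p$ is odd, and $P=4$ if $p=2$. Then $P$ kills the identity of the Moore spectrum $\Sp/P$.

\begin{lemma}\label{frob}
If $p$ is odd, then $\varphi_l$ is divisible by $p$ on $\CP^{M_l-1}$. If $p=2$, then a product of six classes $\varphi_j$, all with $j\geq l$, is divisible by $4$ on $\CP^{M_l-1}$.
\end{lemma}

\begin{proof}
Let $E$ be the endomorphism ring spectrum of $\Sp/p$. A cohomotopy class $f$ vanishes in $E$-cohomology exactly when $f\wedge\id_{\Sp/p}$ is null.

If $p$ is odd, the Thom spectra over $\CP^{p-2}$ are wedges of spheres, and classes on them are determined by their degrees. So $\varphi_1$ is divisible by $p$ on $\CP^{p-2}$, and vanishes there in $E$-cohomology. Hence $\varphi_1^M$ vanishes in $E$-cohomology on $\CP^{(p-1)M-1}$.

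If $p=2$, each $\varphi_j$ is zero in mod $2$ cohomology. A product of $M$ of them therefore has Adams filtration at least $M$. The cohomology of $E$ is free over the exterior algebra on $Sq^1$ and begins in degree $-1$. By (F2), such a product vanishes in $E$-cohomology on $\CP^{M-2}$.

Now let $\beta$ be a twisted $E$-cohomology class on $\CP^\infty$ which vanishes on $\CP^{M-1}$. The sphere bundle of $L^{\oplus M}$ is equivalent to $\CP^{M-1}$. So $\beta=\beta_1\circ z$, where $z$ is the map of Thom spectra given by the zero section of $L^{\oplus M}$. The zero section of $(L^p)^{\oplus M}$ is $z$ followed by the $p$-th power map on each summand. Therefore
$$[p]^*\beta=(\varphi_1^M\cdot[p]^*\beta_1)\circ z.$$
By cellular approximation, $z$ sends the part over $\CP^{M+i}$ to the part over $\CP^i$. It follows that $[p]^*\beta$ vanishes on $\CP^{pM-1}$ if $p$ is odd, and on $\CP^{2M-2}$ if $p=2$.

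For odd $p$, start with $\beta=\varphi_1$ and iterate. We find that $\varphi_l\wedge\id_{\Sp/p}$ is null on $\CP^{M_l-1}$, which implies the claim. For $p=2$, start with a product of three classes $\varphi_j$, which vanishes in $E$-cohomology on $\CP^1$. We find that $f\wedge\id_{\Sp/2}$ is null on $\CP^{2^{l-1}}$ for every product $f$ of three classes $\varphi_j$ with $j\geq l$. As $\Sp/4$ is an extension of $\Sp/2$ by $\Sp/2$, the product of two such $f$ becomes null after smashing with $\Sp/4$. Hence it is divisible by $4$.
\end{proof}

\begin{lemma}\label{product}
Let $f_i\in A_n(\zeta_i)$, $1\leq i\leq t$, and suppose that $f_i$ is divisible by $P$ on $\CP^{\min(m_i-1,n)}$. Suppose that every set $B\subset\{1,\dots,t\}$ with $\sum_{i\in B}m_i\leq n$ has at most $t-a$ elements. Then $f_1\cdots f_t$ is divisible by $P^a$.
\end{lemma}

\begin{proof}
We use filtered spectra $\cdots\to\VV_1\to\VV_0\to\VV_{-1}\to\cdots$ with their usual tensor product. The unit $\mathbf 1$ is $\Sp$ in places $\leq 0$ and is zero elsewhere. Let $\VV$ be obtained from $\mathbf 1$ by putting $\Sp$ in place $1$, with $\VV_1\to\VV_0$ equal to $P$. Filter $Y_{\zeta_i}$ in the same way, with the part over $\CP^{\min(m_i-1,n)}$ in place $1$. By hypothesis, $f_i$ refines to a filtered map to $\VV$.

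The Thom diagonal $Y_{\sum\zeta_i}\to\bigwedge_iY_{\zeta_i}$ deforms into the $2n$-skeleton. By the assumption on the sets $B$, this skeleton lies in place $a$ of the product filtration. So $f_1\cdots f_t$ factors through $(\VV^{\otimes t})_a\to(\VV^{\otimes t})_0=\Sp$. It remains to show that each map $(\VV^{\otimes t})_{j+1}\to(\VV^{\otimes t})_j$ with $j\geq 0$ is divisible by $P$.

Since $P$ is null on $\Sp/P$, we have $\VV\wedge\Sp/P\simeq(\mathbf 1\oplus\mathcal G)\wedge\Sp/P$, where $\mathcal G$ is $\Sp$ concentrated in place $1$. Applying this $t$ times gives
$$\VV^{\otimes t}\wedge\Sp/P\simeq(\mathbf 1\oplus\mathcal G\otimes\mathcal Z)\wedge\Sp/P$$
for some filtered spectrum $\mathcal Z$. Here $\mathcal G\otimes\mathcal Z$ is a shift of the associated graded of $\mathcal Z$, with null transition maps, and $\mathbf 1$ is zero in positive places. So the maps in question become null after smashing with $\Sp/P$. Hence they are divisible by $P$.
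\end{proof}

For odd $p$, apply Lemma \ref{product} to the factors of $C$. By Lemma \ref{frob} we may take $m_i=\min(M_l,w)$ for a factor $\varphi_l$. If $\sum_{i\in B}m_i\leq n$, the other $m_i$ add up to at least $W-n$, and each is at most $w$. So there are at least $(W-n)/w$ of them.

For $p=2$, group the factors having a given value of $\min(M_l,w)$ into blocks of six, leaving out at most five. Assign that value to each block as its $m_i$. These numbers add up to at least $W/6-\sum_{l\leq J+1}M_l\geq W/6-2w$. The same argument gives the stated bound.

Finally, each factor for odd $p$, and each pair of factors for $p=2$, is divisible by $P$ on a point. Lemma \ref{product} with all $m_i=1$ gives $a\geq T_0-2n-1$. \qed

\subsection{Proof of Theorem \ref{agree}}

The statement involves only (\ref{sums}) and $\CP^{2m}$, so we assume $n=2m$. By Theorem \ref{equal} we may assume that the index $\ell$ of Theorem \ref{valuations} exists. By Theorem \ref{anomaly}, $\hat e-\hat e'$ is an invariant class of degree $0$. Thus Theorem \ref{weight}(i) settles (c) for odd $p$, and (a) for $n<p^3/2$. In the rest of (a) we assume $n\geq p^3/2$.

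\subsubsection{The factorization formula}

Consider (a) and (b), and suppose first that $v\geq n^3$. By Theorem \ref{divisible}, both $\hat e$ and $\hat e'$ are divisible by $p^{v-2n-2}$. So their difference is $p^{v-2n-2}$ times a class of degree $0$. By (F3) and induction over the cells, such classes are killed by $p^{n^2+2n}$. Hence $\hat e=\hat e'$.

We now assume $v<n^3$. Since $|r_l-r_l'|\leq v$, Theorem \ref{valuations}(i) shows that
\begin{equation}\label{same}
r_l=r_l'\qquad\text{whenever}\qquad n/M_l-l>\log_p(2n^3).
\end{equation}
Let $C=\prod\varphi_l^{c_l}$ with $c_l=\min(r_l,r_l')$, except that $c_1$ is lowered by one if $p=2$. By (\ref{factor}), $\hat e=Cg$ and $\hat e'=Cg'$, where $g$ and $g'$ are products of classes $[c]^*\eta(b)$. They have the same twist and the same degree. Thus
\begin{equation}\label{formula}
\hat e-\hat e'=C\cdot\delta,\qquad \delta=g-g',\qquad \deg\delta=0,\qquad \Psi\delta=\delta.
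\end{equation}
It suffices to show that the power $p^a$ of Theorem \ref{divisible} kills $\delta$.

\subsubsection{Proof of (b)}

Fix $p$ and take $J=47$. For large $n$, (\ref{same}) gives $\ell\geq J+2$. By (\ref{Tj}), $T_j\geq n/(2M_{j+1})-O(\log n)$ for $j\leq J$. Here and below the implied constants depend only on $p$. Since $M_{j+1}-M_j\geq M_{j+1}/2$, formula (\ref{W}) gives $W\geq 12n-O(\log n)$. By Theorem \ref{divisible},
$$a\geq n/M_{48}-O(\log n).$$
For large $n$ this exceeds the number $D_p(n)$ of Theorem \ref{weight}(iii). So (\ref{formula}) vanishes.

\subsubsection{Proof of (a)}

Take $J=2$ and put $\lambda=1+\frac12\log_p(2n^3)$. As $n/p^2>50$, (\ref{same}) gives $\ell\geq 3$. Hence $T_2\geq 1$, and $T_j\geq n/(2M_{j+1})-\lambda$ for $j=0,1$. By (\ref{W}),
$$W=(p-1)T_0+(p-1)^2T_1+p(p-1)^2T_2\geq n-\frac n{2p}-p(p-1)\lambda+p(p-1)^2T_2.$$
Theorem \ref{divisible}, with $w=p^2(p-1)$, now gives
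\begin{equation}\label{a}
a\geq\Big(1-\frac1p\Big)T_2-\frac{n}{2p^3(p-1)}-\frac\lambda p.
\end{equation}

If $n<p^4/2$, then $\lambda\leq 7$, and the right side of (\ref{a}) is at least $0.99-0.26-0.07>0$. So $a\geq 1$. By Theorem \ref{weight}(ii), $p\delta=0$.

If $n\geq p^4/2$, put $z=n/p^3>50$. Then $\lambda\leq 6+\frac32\log_pz$, and (\ref{same}) gives $\ell\geq 4$. So also $T_2\geq n/(2M_3)-\lambda$, and (\ref{a}) yields
$$a\geq \frac z2-\frac{z}{2(p-1)}-\lambda\geq 0.49z-6-\frac32\log_pz\geq 1+0.04z\geq 1+\frac{4n}{p^4}.$$
Again $p^a\delta=0$ by Theorem \ref{weight}(ii).

\subsubsection{Proof of (c)}

Only $p=2$ remains. Let $Z$ be the $4m$-fold suspension of the dual of the Thom spectrum on which $\hat e$ is defined. It is connective and has even cells. By Theorem \ref{valuations}(iii), the torsion class $\hat e-\hat e'\in\pi_{4m}Z$ has Adams filtration at least $v-1\geq m+5$.

The kernel of the surjection $H^*(Z\wedge H\ZZ;\FF_2)\to H^*(Z;\FF_2)$ satisfies the hypothesis of (F2) with $b=2$. So $Z\to Z\wedge H\ZZ$ is injective on the Adams $E_2^{s,s+4m}$-term when $s+4m<2+U(s-1)$. Since $U(6)=16$, $U(7)=19$ and $U(8)=24$, this holds for $2\leq m\leq 4$ and all $s\geq m+5$. The Adams spectral sequence of $Z\wedge H\ZZ$ collapses. Hence a nonzero class in such a filtration has nonzero Hurewicz image, and cannot be torsion. Therefore $\hat e=\hat e'$. \qed

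\section{The valuations of the degrees}\label{arith}

In this section we prove Theorem \ref{valuations}, using only (\ref{sums}). We extend $\nu_p$ to $\CC_p$.

\subsection{Proof of (i) and (ii)}

Consider the character of $(\xi-\xi')\otimes\CC$,
$$H(Z)=\sum_i(Z^{d_i}+Z^{-d_i})-\sum_i(Z^{d_i'}+Z^{-d_i'}).$$
By (\ref{sums}), $H(e^t)$ vanishes to order $N$ at $t=0$. So $(Z-1)^N$ divides $H$ in $\ZZ[Z^{\pm1}]$.

Fix $j\geq 0$. For the indices $i$ with $v_i>j$ put $y_i=(d_i/p^j)^2$, and define $y_i'$ likewise. Let $\sigma_s=\sum y_i^s-\sum y_i'^{\,s}$, so that $\sigma_0=r_{j+1}-r_{j+1}'$. For $t\in\CC_p$ with $\nu_p(t)>1/(p-1)$,
\begin{equation}\label{trace}
2\sum_{s\geq 0}\sigma_s\frac{t^{2s}}{(2s)!}=\frac1{p^{j+1}}\sum_{Z^{p^{j+1}}=e^{pt}}H(Z).
\end{equation}
For each $Z$ in this sum, $Z^{p^j}$ is $e^t$ times a $p$-th root of unity. So $\nu_p(Z^{p^j}-1)\geq 1/(p-1)$. Since $\nu_p(z^p-1)=p\,\nu_p(z-1)$ whenever $\nu_p(z-1)<1/(p-1)$, we get $\nu_p(Z-1)\geq 1/M_{j+1}$. Thus (\ref{trace}) has valuation at least
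$$E=N/M_{j+1}-j-1$$
on the whole disc. The $p$-adic Cauchy estimates give
\begin{equation}\label{cauchy}
\nu_p\Big(\frac{2\sigma_s}{(2s)!}\Big)\geq E-\frac{2s}{p-1}.
\end{equation}
The case $s=0$ is (i). For $s\geq 1$, Legendre's formula gives $\nu_p((2s-1)!)\geq\frac{2s}{p-1}-2-\log_p(2s)$. Hence
\begin{equation}\label{newton}
\nu_p(\sigma_s/s)\geq E-2-\log_p(2s).
\end{equation}

For (ii), we may assume $r_\ell<r_\ell'$. As $\sum r_l=\sum r_l'$, some $r_l$ with $l>\ell$ is positive. So $c_\ell=r_\ell\geq 1$. Let $j\leq\ell-2$. Let $q$ be the number of indices with $j<v_i<\ell$, and let $h$ be the sum of $v_i-j$ over these indices. Then $1\leq q\leq v$.

The two lists have equally many entries of each valuation from $j+1$ to $\ell-2$, and $\ud'$ has fewer entries of valuation $\ell-1$. Consider the coefficients of $T^q$ in
$$f(T)=\prod(1-y_iT)\qquad\text{and}\qquad \tilde f(T)=\prod(1-y_i'T).$$
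The first has valuation exactly $2h$, since it has a unique term of least valuation. The second has valuation greater than $2h$.

Put $E'=E-2-\log_p(2v)$. We claim that $2h\geq E'$. This is clear if $E'\leq 2$. Otherwise, (\ref{newton}) and the identity
$$f(T)/\tilde f(T)=\exp\Big(-\sum_{s\geq 1}\sigma_sT^s/s\Big)$$
show that the coefficients of $f-\tilde f$ up to $T^q$ have valuation at least $E'$. The claim follows. Finally,
$$\sum_{l>j}c_l\geq\sum_{j<l\leq\ell}r_l=h+(\ell-j)r_\ell\geq \frac{E'}2+2,$$
which implies (\ref{Tj}). \qed

\subsection{Proof of (iii)}

Let $p=2$ and $j=0$, so that the $y_i$ are the squares of the even degrees. We may assume $v\leq 9$. By (i), $16$ divides $r_1-r_1'$, so $\sigma_0=0$. Applying (\ref{sums}) to the polynomials (\ref{Q}), we obtain
\begin{align}
\sigma_2-10\sigma_1&\equiv 0\pmod{2^7}&&(m\geq 2),\label{q2}\\
\sigma_3-27\sigma_2+179\sigma_1&\equiv 0\pmod{2^{10}}&&(m\geq 3),\label{q3}\\
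\sigma_4-52\sigma_3+854\sigma_2-4628\sigma_1&\equiv 0\pmod{2^{15}}&&(m\geq 4).\label{q4}
\end{align}

Let $a=\ell-1\geq 1$. We may assume that the valuation $a$ occurs $\Delta>0$ more times in $\ud$ than in $\ud'$. Delete the common part of the two lists of positive valuations. The remaining lists have the same length and the same sum, and the second has all entries at least $a+1$. So their length exceeds $\Delta$, and $v\geq(\Delta+1)(a+1)$.

If $a=1$, then $\sigma_1\equiv4\Delta\pmod{16}$ and $\sigma_2\equiv16\Delta\pmod{32}$. By (\ref{q2}), $4\mid\Delta$. This gives $v\geq 10$, which is excluded. If $a=2$, then $\sigma_1\equiv16\Delta\pmod{32}$ and $64\mid\sigma_2$. By (\ref{q2}), $\Delta$ is even. So the only possible pairs of lists of positive valuations are
$$(2,2,5),\,(3,3,3);\qquad(3,5),\,(4,4);\qquad(3,6),\,(4,5);\qquad(1,3,5),\,(1,4,4).$$
In particular $v\geq 8$, which proves the case $m=2$.

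For the first three pairs, $\nu_2(\sigma_1)\leq 6$ while $2^8$ divides $\sigma_2$ and $\sigma_3$. This contradicts (\ref{q3}). So $v\geq 9$ if $m\geq 3$.

It remains to exclude the last pair when $m=4$. Let $y_1\equiv y_1'\equiv4\pmod{32}$ be the squares of the two degrees of valuation $1$, and put $\epsilon=y_1-y_1'$. Then
$$\sigma_1\equiv\epsilon+64\pmod{128},\qquad \sigma_s\equiv y_1^s-y_1'^{\,s}\pmod{2^{6s}}.$$
Hence $2^8$ divides $\sigma_2$ and $\sigma_3$, and by (\ref{q3}) it divides $\sigma_1$. So $\nu_2(\epsilon)=6$. It follows that $\nu_2(\sigma_2)=9$, $\nu_2(\sigma_3)=10$ and $\nu_2(\sigma_4)\geq 11$. By (\ref{q3}) again, $2^9\mid\sigma_1$. The left side of (\ref{q4}) therefore has valuation exactly $10$, a contradiction. \qed

\end{document}
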